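\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}{Problem}
\newtheorem*{indh}{Induction Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\oo}{\omega_1}
\newcommand{\oot}{\omega_2}
\newcommand{\rs}{{\upharpoonright}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ucal}{\mathcal U}
\newcommand{\acal}{\mathcal A}
\newcommand{\dcal}{\mathcal D}

\title{A Unique Suslin Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two trees of height $\oo$ are \emph{club isomorphic} if their restrictions
to some closed unbounded set of levels are isomorphic. We prove that it is
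consistent with ZFC that Suslin trees exist and any two normal Suslin trees
are club isomorphic. In particular, the existence of a Suslin tree does not
imply the existence of a free Suslin tree.
\end{abstract}

\maketitle

\section{Introduction}

U. Abraham and S. Shelah established in \cite{AS} the consistency of the
following statement: \emph{any two normal Aronszajn trees are isomorphic on a
club set of levels}. This statement makes all Aronszajn trees special, so it
rules out Suslin trees. Our subject is the corresponding question for Suslin
trees, which goes back to the same paper: can there be exactly one of them?
We first fix the terminology.

\begin{definition}
By a \emph{tree} we mean a rooted tree of height $\oo$ with countable levels.
It is \emph{pruned} if every node has extensions on all higher levels. A
pruned tree is \emph{normal} if every node has two incomparable extensions
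and the nodes of limit height are determined by their predecessors. Trees $T$
and $U$ are \emph{club isomorphic} if $T\rs C\cong U\rs C$ for some club
$C\subset\oo$, where $T\rs C$ consists of the nodes whose height is in $C$.
\end{definition}

Write $T\otimes U$ for the levelwise product, and $T[t]$ for the \emph{cone}
of the nodes comparable with $t$. A normal Suslin tree $T$ is \emph{free} if
$T[t_0]\otimes\dots\otimes T[t_n]$ is Suslin whenever $t_0,\dots,t_n$ are
distinct nodes of the same height.

\begin{fact}\label{f:prod}
If $T$ and $U$ are club isomorphic normal trees, then $T\otimes U$ is not
Suslin. So if any two normal Suslin trees are club isomorphic, then there is
no free Suslin tree.
\end{fact}

\begin{proof}
It suffices to find an uncountable antichain in $(T\otimes T)\rs C$ for a
given club $C$. For $\xi<\oo$ choose a node $t_\xi$ higher than all the nodes
chosen earlier, and distinct extensions $t'_\xi,t''_\xi$ of $t_\xi$ on a
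common level from $C$. The pairs $(t'_\xi,t''_\xi)$ form an antichain. For the
second statement consider two cones of a free tree.
\end{proof}

The closest earlier results are these. Abraham and Shelah \cite{AS} built a
model with few Suslin trees. It has a free tree such that every Suslin tree
contains, on a club, a copy of a finite product of its cones. J. Krueger
\cite{K} obtained a model with a Suslin tree in which any two normal
Aronszajn trees \emph{without} Suslin subtrees are club isomorphic. He also
showed that a given free tree can be kept Suslin while its freeness is
destroyed. As far as we know, the uniqueness question has remained open. So
has the question of Shelah and Zapletal \cite{SZ} whether a free Suslin tree
exists as soon as some Suslin tree does. Theorem \ref{tm:main} settles both:
consistently there is exactly one normal Suslin tree up to club isomorphism,
and hence there is no free one.

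The main idea comes from L. Soukup's construction \cite{So} of a non-trivial
graph on $\oo$ that is isomorphic to each of its uncountable induced
subgraphs, up to finitely many vertices. He adds the isomorphisms one by one.
At each step he splits the vertices into pieces that are eventually closed
under the earlier isomorphisms, and groups the pieces into infinite blocks.
The new isomorphism must preserve the blocks and must create no loop among
the pieces. We impose this pattern on one level of a Suslin tree, and use it
to build generic conditions in a countable support iteration. Countable
approximations to automorphisms of a Suslin tree were used by Krueger and
Stejskalov\'a \cite{KS}, whose separation condition serves a similar purpose.
Our limit step follows the proofs that countable support iterations preserve a
Suslin tree \cite{AS2,M}.

Our iteration adds reals cofinally often, so it does not touch the next
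question.

\begin{problem}
Is it consistent with CH that there is exactly one normal Suslin tree up to
club isomorphism?
\end{problem}

For proper forcing we refer to \cite{A}. In posets $q\le p$ means that $q$ is
stronger. Trees grow upwards, and for trees the words \emph{dense},
\emph{open} and \emph{forcing} refer to this direction. ``Above'' means $\ge$.
We write $T_\xi$ for the $\xi$th level of $T$, $\hgt(t)$ for the height of $t$,
and $t\rs\xi$ for the node of height $\xi$ below $t$. A \emph{subtree} is a
downward closed subset.

$S^n$ is the levelwise $n$th power of $S$, where $n\ge1$. A product of subtrees
of powers of $S$ is regarded as a subtree of a power of $S$. A
\emph{projection} is a map of the form
$(s_0,\dots,s_{n-1})\mapsto(s_{i_0},\dots,s_{i_{k-1}})$. A \emph{homomorphism}
is a map $U\rs C\to T\rs C$, with $C$ a club, that preserves heights and
the order.

Throughout, $\chi$ is a large enough regular cardinal.

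\section{Models with more than one Suslin tree}

The observations in this section are known. They show what the tree that we
are looking for cannot be like. Call a tree $B\subset\omega^{<\oo}$
\emph{coherent} if each of its levels consists of all the finite modifications
of a single function.

\begin{theorem}\label{tm:many}
There are two normal Suslin trees which are not club isomorphic in each of the
following cases:
\begin{enumerate}
\item there is a free Suslin tree,
\item there is a coherent Suslin tree.
\end{enumerate}
\end{theorem}

\begin{proof}
Case (1) is in Fact \ref{f:prod}. Let $B$ be a coherent Suslin tree. Replacing
by $0$ the values at all odd, respectively all even, coordinates, we get normal
trees $B^0$ and $B^1$. By coherence $B\cong B^0\otimes B^1$. So both factors
are Suslin, and Fact \ref{f:prod} applies.
\end{proof}

This covers the models of $\diamondsuit$ and the extensions by a Cohen real,
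see \cite{DJ,T}. Much finer decompositions of coherent trees can be found in
\cite{L,SF}. Thus our tree has to be homogeneous but far from coherent, and we
have to control its homomorphic images. The following lemma about such images
will be used many times.

\begin{lemma}\label{lm:cover}
Let $U$ be pruned, $T$ Suslin, $g:U\rs C\to T\rs C$ a homomorphism and
$u\in U$. Then there is $t\in T\rs C$ such that every $t'\ge t$ in $T\rs C$ is
of the form $g(u')$ with $u'\ge u$.
\end{lemma}

In this situation we say that $u$ \emph{covers} $t$ via $g$.

\begin{proof}
Let $Y$ be the subtree generated by the nodes $g(u')$ with $u'\ge u$. The
minimal nodes of $T\setminus Y$ form an antichain, so their heights are
bounded. Any $t\in Y\rs C$ whose height exceeds this bound and $\hgt(u)$ works.
\end{proof}

By the same argument, a homomorphism of a Suslin tree into itself is either the
identity on a cone or has only countably many fixed points. This is why generic
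isomorphisms have to avoid loops.

\section{Generic construction of a unique Suslin tree}

The assumptions of the next theorem hold in $L$.

\begin{theorem}\label{tm:main}
If $\diamondsuit^*$ holds and $2^{\oo}=\oot$, then there is a proper,
$\oot$-c.c.\ poset $P$ such that in $V^P$
\begin{enumerate}
\item there is a normal Suslin tree,
\item any two normal Suslin trees are club isomorphic,
\item every non-special Aronszajn tree has a Suslin subtree.
\end{enumerate}
\end{theorem}

\begin{proof}
We build a tree $S$ in the ground model and then iterate with countable
support. Along the iteration we enlarge a family $\ucal$ of subtrees of powers
of $S$, all of which are kept Suslin. If no finite product of members of
$\ucal$ adds a cofinal branch to a given Aronszajn tree, then we specialize
that tree. If a Suslin tree escapes this, then one of its cones will lie in a
homomorphic image of a member of $\ucal$, and we make that cone club
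isomorphic to $S$.

We begin with $S$. Recall that $\diamondsuit^*$ implies CH. By coding, it gives
countable families $\acal_\delta$, $\delta<\oo$, with the following property.
If $D$ is a set of $k$-tuples of members of $\omega^{<\oo}$ of equal length, and
$D$ has countably many tuples of each length, then
$D\rs\delta\in\acal_\delta$ for club many $\delta$.

For $s,t\in\omega^{<\oo}$ with $\dom s\le\dom t$, let $s*t$ be the result of
overwriting the beginning of $t$ by $s$. We define a normal tree
$S\subset\omega^{<\oo}$ closed under $*$. Put $S_0=\{\emptyset\}$ and
$S_{\xi+1}=\{s^\frown n:s\in S_\xi,\ n<\omega\}$. For limit $\delta$ choose, by
a diagonalization of length $\omega$, functions $a^\delta_n\in\omega^\delta$,
$n<\omega$, with all proper initial segments in $S\rs\delta$, such that
\begin{itemize}
\item no two of them agree on a final segment of $\delta$,
\item every $k$-tuple of distinct ones has a restriction in every
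$D\in\acal_\delta$ that is a dense subset of $(S\rs\delta)^k$.
\end{itemize}
Let $S_\delta$ be the union of the \emph{tail classes}
$\{s*a^\delta_n:s\in S\rs\delta\}$, $n<\omega$. Each tail class has an element
above every node of $S\rs\delta$.

A \emph{stock} is a family of pruned subtrees of finite powers of $S$ which
contains $S$ and is closed under taking cones. The initial stock $\ucal_0$
consists of the trees generated by the sets
\[
\{(s_0*t,\dots,s_{n-1}*t):t\in S,\ \hgt(t)\ge\hgt(s_0)\},
\qquad (s_0,\dots,s_{n-1})\in S^n.
\]

The next definition will be applied in generic extensions as well.

\begin{definition}\label{df:good}
Let $M\prec H(\chi)$ be countable, $S\in M$ and $\delta=M\cap\oo$. A
\emph{path} of a subtree $U\in M$ of $S^n$ is a tuple $b\in(S_\delta)^n$ such
that $b\rs\xi\in U$ for all $\xi<\delta$. We do not require $b\in U$. The path
is \emph{generic} if every dense subset of $U$ belonging to $M$ contains
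$b\rs\xi$ for some $\xi<\delta$.

Let $\ucal\in M$ be a stock, and let $E$ be an equivalence relation on
$S_\delta$ whose classes are unions of tail classes. We say that $M$ is
\emph{good for $(\ucal,E)$} if the following hold.
\begin{itemize}
\item[(I)] The coordinates of any path of any $U\in\ucal\cap M$ lie in a single
$E$-class, called the \emph{class} of the path.
\item[(II)] Every finite subset of an $E$-class is contained in the set of
coordinates of a path of some $U\in\ucal\cap M$.
\item[(III)] If $b^j$ is a path of $U^j\in\ucal\cap M$ for $j\le k$, and the
classes of these paths are pairwise distinct, then $(b^0,\dots,b^k)$ is a
generic path of $U^0\otimes\dots\otimes U^k$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lm:start}
In $V$, every countable $N\prec H(\chi)$ containing $S$ and
$\langle\acal_\delta:\delta<\oo\rangle$ is good for $\ucal_0$ and the partition
into tail classes.
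\end{lemma}

\begin{proof}
(I) and (II) are clear. Let $\delta=N\cap\oo$. If $D\in N$ is dense in $S^k$,
then $D\rs\delta$ is dense in $(S\rs\delta)^k$. It belongs to $\acal_\delta$
because $\delta$ lies in every club from $N$. So the tuples of distinct
$a^\delta_n$'s are generic paths of the powers of $S$.

Given $b^j$ and $U^j$ as in (III), take distinct $n_j$ and a large
$\xi<\delta$ such that all coordinates of $b^j$ agree with $a^\delta_{n_j}$ from
$\xi$ on. Overwriting initial segments gives an isomorphism, lying in $N$,
between the part of $U^j$ above $b^j\rs\xi$ and the part of $S$ above
$a^\delta_{n_j}\rs\xi$. It sends $b^j$ to $a^\delta_{n_j}$, and (III) follows.
\end{proof}

\begin{lemma}\label{lm:good}
Let $M$ be good for $(\ucal,E)$ and $\delta=M\cap\oo$.
\begin{itemize}
\item[(a)] Every member of $\ucal$ is Suslin.
\item[(b)] If $U\in\ucal\cap M$ and $u\in U\rs\delta$, then every $E$-class is
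the class of some node of $U_\delta$ above $u$.
\item[(c)] If $b$ is a generic path of $U$ and also a path of a subtree $Y\in M$
of $U$, then $U[b\rs\xi]\subset Y$ for some $\xi<\delta$.
\item[(d)] For $i\le k$ let $b_i$ be a path of a subtree $Y_i\in M$ of a power
of $S$, and assume that all their coordinates lie in one $E$-class. Then there
are $U\in\ucal\cap M$, a path $c$ of $U$ and projections $\pi_i:U\to Y_i$ with
$\pi_i(c)=b_i$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $U\in\ucal\cap M$ and let $A\in M$ be a maximal antichain of $U$. By
(III) every node of $U_\delta$ is strictly above a member of $A$, so $A$ is
countable. By elementarity no member of $\ucal$ has an uncountable antichain.
In particular the normal tree $S$ is Suslin, so its powers have no uncountable
chains.

(b) Via the first coordinate, $u$ covers some $s\in S\rs\delta$. The given class
has an element above $s$, and this element is the first coordinate of a node
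of $U_\delta$ above $u$.

(c) The set $\{u\in U:u\notin Y\text{ or }U[u]\subset Y\}$ is dense.

(d) By (II) there are $U\in\ucal\cap M$, a path $c$ and projections with
$\pi_i(c)=b_i$. Apply (c) to
$\{u\in U:\pi_i(u)\in Y_i\text{ for all }i\}$ and replace $U$ by a cone.
\end{proof}

Now we describe the two kinds of iterands. Assume that $\ucal$ is a stock of
Suslin trees.

For a tree $T$ let $\Sp(T)$ be the poset of the finite partial functions from
$T$ to $\omega$ that are injective on chains. If $T$ is Aronszajn, then $\Sp(T)$
is c.c.c.\ and makes $T$ special \cite{BMR}. We say that $\ucal$ \emph{catches}
$T$ if some finite product of members of $\ucal$ forces that $T$ has a cofinal
branch. As $\ucal$ is closed under cones, in the opposite case every such
product forces that $T$ has no cofinal branch.

\begin{definition}\label{df:target}
A \emph{target} for $\ucal$ consists of a normal Suslin tree $T$, a cone
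$T^*=T[t^*]$, a tree $R\in\ucal$, a club $C$ with $\min C>\hgt(t^*)$ and a
homomorphism $f:R\rs C\to T\rs C$ such that
\begin{itemize}
\item $T^*\rs C\subset\ran f$,
\item for $\gamma\in C$ the levels $S_\gamma$ and $T^*_\gamma$ are infinite, and
each of their nodes has infinitely many extensions on every later level from
$C$.
\end{itemize}
The poset $Q$ of the target consists of the isomorphisms
$p:S\rs c\to T^*\rs c$, where $c$ is a closed bounded subset of $C$. It is
ordered by end-extension. For $p\neq\emptyset$ put $\tp(p)=\max c$.
\end{definition}

There is always a target: take $T=T^*=R=S$, $C=\oo\setminus\{0\}$ and the
identity map. We tacitly consider only non-empty conditions.

Let $p\in Q$ and $\gamma=\tp(p)$. A \emph{pair over $p$} is a node $(s,t)$ of
$(S\otimes T^*)\rs C$ of height greater than $\gamma$ such that
$p(s\rs\gamma)=t\rs\gamma$. We have two ways of extending $p$.
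\begin{itemize}
\item[(E1)] Let $\gamma'\in C$, $\gamma'>\gamma$. Every finite injective function
consisting of pairs over $p$ of height $\gamma'$ is contained in some $q\le p$
with $\tp(q)=\gamma'$.
\item[(E2)] Let $(s_i,t_i)$, $i<n$, be pairs over $p$, of any heights, with the
nodes $s_i\rs\gamma$ pairwise distinct. Then some $q\le p$ contains all of
them.
\end{itemize}
For (E1) add the single level $\gamma'$, using the infinite splitting. For (E2)
prolong the pairs to a common height, and then use (E1) to add the finitely many
relevant levels in increasing order. By (E1), forcing with $Q$ adds an
isomorphism between $S$ and $T^*$ on a closed unbounded set of levels.

This isomorphism ties together members of $\ucal$, and the resulting trees have
to be put into the stock. By a \emph{forest} we mean a directed multigraph which
has no cycle when the directions are ignored. In particular it has no loops and
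no multiple edges.

\begin{definition}\label{df:diagram}
A \emph{diagram} $\Pi$ consists of a finite non-empty forest, a tree
$U^j\in\ucal$ for each vertex $j$, and projections $\sigma_e:U^j\to S$ and
$\rho_e:U^k\to R$ for each edge $e$ from $j$ to $k$. Put
$\tau_e=f\circ\rho_e$ and $U^\Pi=\bigotimes_jU^j$. For $u=(u^j)_j$ we write
$\sigma_e(u)$ and $\tau_e(u)$ instead of $\sigma_e(u^j)$ and $\tau_e(u^k)$.

A node or path $u$ of $U^\Pi$ \emph{obeys} $p\in Q$ if
$\hgt(u)\ge\gamma=\tp(p)$ and
\[
p(\sigma_e(u\rs\gamma))=\tau_e(u\rs\gamma)\quad\text{for every edge }e.
\]
If $H\subset Q$ is generic, then $W^\Pi$ is the set of those $u\in U^\Pi$ which,
for each $q\in H$, have an extension in $U^\Pi$ obeying $q$. The family
$\ucal^H$ consists of the cones $W^\Pi[u]$ such that $\Pi$ is connected,
$u\in W^\Pi$, and the nodes $\sigma_e(u)$ are distinct for distinct edges $e$.
\end{definition}

A node which obeys $q$ also obeys all weaker conditions. The set $W^\Pi$ is a
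subtree, and it is the product of the corresponding sets for the components of
$\Pi$. If $\oo$ is preserved, then $W^\Pi$ is empty or pruned, because its levels
are countable. In that case $\ucal^H$ is a stock. Diagrams with one vertex show
that $\ucal\subset\ucal^H$.

We define a countable support iteration
$\langle P_\alpha,\dot Q_\beta:\alpha\le\oot,\ \beta<\oot\rangle$ together with
stocks $\ucal_\alpha$ in the models $V_\alpha=V[G_\alpha]$. At each stage a
bookkeeping function hands us an object from $H(\oot)^{V_\alpha}$.
\begin{itemize}
\item Let $\alpha$ be odd. If the object is an Aronszajn tree $T$ not caught by
$\ucal_\alpha$, then $Q_\alpha=\Sp(T)$. Otherwise $Q_\alpha$ is trivial. In both
cases $\ucal_{\alpha+1}=\ucal_\alpha$.
\item Let $\alpha$ be even. If the object is a target for $\ucal_\alpha$, then
$Q_\alpha$ is its poset. Otherwise we use the poset of the identity target. We
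put $\ucal_{\alpha+1}=(\ucal_\alpha)^H$, where $H$ is the generic filter on
$Q_\alpha$.
\item For limit $\alpha$ let $\ucal_\alpha=\bigcup_{\eta<\alpha}\ucal_\eta$.
\end{itemize}
Our poset is $P=P_{\oot}$.

We do not claim that the even iterands are proper. They will have generic
conditions over good models, and this will be enough. To state what is
preserved, assume that the iteration has been defined up to $\beta$. Call a
countable $N\prec H(\chi)$ in $V$ \emph{suitable} if it contains $S$,
$\langle\acal_\delta:\delta<\oo\rangle$ and the construction up to $\beta$.

For such an $N$ let $\delta=N\cap\oo$, and let $I$ be the set of even ordinals
in $N\cap\oot$. Fix a bijection between the tail classes of $S_\delta$ and the
finitely supported functions from $I$ to $\omega$. For
$\alpha\in N\cap(\oot+1)$ declare two nodes of $S_\delta$ to be
$E_\alpha$-equivalent if the functions assigned to their tail classes agree on
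$I\setminus\alpha$. Then:
\begin{itemize}
\item the $E_0$-classes are the tail classes,
\item $E_{\alpha+1}=E_\alpha$ if $\alpha$ is odd,
\item each $E_{\alpha+1}$-class is a union of infinitely many $E_\alpha$-classes
if $\alpha\in I$,
\item $E_\alpha=\bigcup\{E_\eta:\eta\in N\cap\alpha\}$ if $\alpha$ is a limit,
\item $E_\alpha$ has infinitely many classes if $\alpha<\oot$.
\end{itemize}
For $\alpha\in N\cap(\beta+1)$, a condition $q\in P_\alpha$ is \emph{$N$-good} if
it is $(N,P_\alpha)$-generic and forces that $N[G_\eta]$ is good for
$(\ucal_\eta,E_\eta)$ for every $\eta\in N\cap(\alpha+1)$.

\begin{indh}\mbox{}
\begin{itemize}
\item[(A)] If $N$ is suitable, then every $p\in P_\beta\cap N$ has an $N$-good
extension.
\item[(B)] If $\beta<\oot$, then the separative quotient of $P_\beta$ has a dense
subset of size at most $\oo$, and CH holds in $V_\beta$.
\end{itemize}
\end{indh}

We postpone its verification to Lemmas \ref{lm:iter} and \ref{lm:size}, and show
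first that it yields the theorem.

By (A) the poset $P_\beta$ is proper. By (A) and Lemma \ref{lm:good}(a),
$\ucal_\beta$ is a stock of Suslin trees in $V_\beta$. So the construction can
be continued, and by (B) the next iterand has size at most $\oo$. Taking
$\beta=\oot$ we see that $S$ is Suslin in the final model, which is (1).

By (B), CH and the $\Delta$-system lemma for the supports, $P$ is $\oot$-c.c.
Hence every member of $H(\oot)$ of the final model appears in some $V_\alpha$
with $\alpha<\oot$. By (B) and $2^{\oo}=\oot$ we can arrange the bookkeeping so
that each of them is handed to us at cofinally many odd and cofinally many even
stages.

\begin{lemma}\label{lm:caught}
In the final model let $T$ be a non-special Aronszajn tree. Then $T$ has a Suslin
subtree. If $T$ is normal, then there is a homomorphism $R\rs C\to T\rs C$ for
some $R\in\ucal_{\oot}$ and some club $C$.
\end{lemma}

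\begin{proof}
We may assume that $T$ was handed to us at an odd stage $\alpha$. It was not
specialized, so in $V_\alpha$ there are a product $Z=\bigotimes_{j\le k}U^j$ of
members of $\ucal_\alpha$ and a $Z$-name $\dot x$ for a cofinal branch of $T$.
Let $D_\xi$ be the dense open set of the nodes of $Z$ that decide the element
of $\dot x$ of height $\xi$.

By (A) and density, the generic filter contains an $N$-good condition for some
suitable $N$ containing $\alpha$ and names for these objects. Let
$\delta=N\cap\oo$. By Lemma \ref{lm:good}(b) there are $b^j\in U^j_\delta$ whose
$E_\alpha$-classes are distinct but lie in a single $E_{\alpha+2}$-class. By
(III) at stage $\alpha$, for each $\xi<\delta$ the tuple $b=(b^j)_j$ has a proper
restriction in $D_\xi$.

Apply Lemma \ref{lm:good}(d) to $M=N[G_{\alpha+2}]$. We get
$R\in\ucal_{\alpha+2}\cap M$, a path $c$ of $R$ and a projection $\pi:R\to Z$
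with $\pi(c)=b$. By elementarity $c$ is a path of the subtree
\[
Y=\{r\in R:\forall\xi<\oo\ \exists r'\in R\ (r'\ge r\text{ and }\pi(r')\in D_\xi)\}.
\]
Using Lemma \ref{lm:good}(c), replace $R$ by a cone contained in $Y$. Now each
$\pi^{-1}D_\xi$ is dense and open in the Suslin tree $R$. So it contains all the
nodes of height at least $h(\xi)$, for some $h(\xi)<\oo$.

The nodes of $T$ that are forced into $\dot x$ by some $\pi(r)$, $r\in R$, form an
uncountable subtree. Incomparable nodes need incomparable witnesses $r$, and $R$
is Suslin in the final model. So this subtree is Suslin.

Finally let $T$ be normal, and let $C$ be the club of limit ordinals closed under
$h$. If $\gamma\in C$ and $r\in R_\gamma$, then $\pi(r)$ decides $\dot x$ below
$\gamma$. By normality it also decides the element $f(r)$ of $\dot x$ of height
$\gamma$. This $f$ is a homomorphism.
\end{proof}

This gives (3). To see (2), let $T$ be a normal Suslin tree in the final model
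and let $t\in T$. Apply Lemma \ref{lm:caught} to $T[t]$, then apply Lemma
\ref{lm:cover}, and thin out the club. We obtain a target with $t^*\ge t$. It is a
target for $\ucal_\alpha$ in $V_\alpha$ for all large $\alpha$, so $T[t^*]$ is
club isomorphic to $S$.

Thus such nodes $t^*$ are dense in $T$, and we can choose an infinite maximal
antichain of them. It is countable. Intersecting countably many clubs, we find a
club $C$ such that $T\rs C$ is the disjoint sum of $\omega$ copies of $S\rs C$.
The same is true for every smaller club. Since $T$ was arbitrary, (2) follows.

It remains to verify the induction hypothesis. We start with the odd steps,
which are the easier ones.

\begin{lemma}\label{lm:spec}
Let $M$ be good for $(\ucal,E)$, where $E$ has infinitely many classes. Let
$T\in M$ be an Aronszajn tree not caught by $\ucal$. Then $M[H]$ is good for
$(\ucal,E)$ for every generic $H\subset\Sp(T)$.
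\end{lemma}

\begin{proof}
Since $\Sp(T)$ is c.c.c., $\ucal\cap M[H]=\ucal\cap M$. So only (III) needs a
proof. Let $Z\in M$ be a finite product of members of $\ucal$. By Lemma
\ref{lm:good}(b) and (III), every node of $Z\cap M$ lies below a node of $Z$ which
belongs to all the dense open subsets of $Z$ from $M$. By elementarity $Z$ is
$\omega$-distributive. Hence $Z$ forces that $T$ is Aronszajn and that $\Sp(T)$ is
c.c.c.

Let $\dot D\in M$ be an $\Sp(T)$-name for a dense open subset of $Z$. It suffices
to show that the set $D'=\{w\in Z:{}\Vdash w\in\dot D\}$, which is in $M$, is
dense. Given $u\in Z$, let $F$ be a generic branch of $Z$ through $u$. The
conditions of $\Sp(T)$ that force some element of $F$ into $\dot D$ form a dense
set, and this set has a countable predense subset $A$. Some $w\in F$ lies above
$u$ and above witnesses for all the members of $A$. Every member of $A$ forces
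$w\in\dot D$, so $w\in D'$.
\end{proof}

We turn to the even steps. The next lemma is the reason for excluding loops: along
a forest the equations of a diagram can be solved one after the other.

\begin{lemma}\label{lm:lift}
Let $Q$ be the poset of a target, $\Pi$ a diagram, and let $u\in U^\Pi$ obey
$p\in Q$. Put $\gamma=\tp(p)$. Let $K$ be a set of vertices which meets each
component in a non-empty connected set. Call an edge \emph{outer} if it has an end
outside $K$. Then there are
\begin{itemize}
\item nodes $v^j\ge u^j$ of $U^j$ for $j\in K$, and
\item for each outer edge $e$, a pair $(s_e,t_e)$ over $p$ with
$s_e\rs\gamma=\sigma_e(u\rs\gamma)$,
\end{itemize}
with the following property. Suppose that $q\le p$ contains these pairs, and that
nodes $w^j\ge v^j$ of height $\tp(q)$ are given for $j\in K$. Then there are nodes
$w^j\ge u^j$ of the same height for $j\notin K$ such that
$q(\sigma_e(w))=\tau_e(w)$ for every outer edge $e$.
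\end{lemma}

\begin{proof}
Each vertex $j\notin K$ has a unique edge $e(j)$ leading towards $K$, and these
are exactly the outer edges. Call the other end of $e(j)$ the \emph{parent} of
$j$. Of the two maps $\sigma_{e(j)}$ and $\tau_{e(j)}$, let $g_j$ be the one that
belongs to $j$ and $g'_j$ the one that belongs to its parent.

We treat all the vertices in order of decreasing distance from $K$. At the vertex
$j$ choose $v^j\ge u^j$ whose height is in $C$, is greater than $\gamma$, and is at
least $\hgt(x_i)$ for every $i$ with parent $j$. If $j\notin K$, then use Lemma
\ref{lm:cover} to choose also a node $x_j$ covered by $v^j$ via $g_j$, with
$\hgt(x_j)\in C$.

For $j\notin K$ with parent $k$ put $x'_j=g'_j(v^k)\rs\hgt(x_j)$. Since $u$ obeys
$p$, the nodes $x_j$ and $x'_j$, taken in the appropriate order, form a pair over
$p$. This is the pair assigned to $e(j)$.

Given $q$ and the nodes $w^j$ for $j\in K$, we choose the other nodes
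$w^j\ge v^j$ in order of increasing distance from $K$. Let $k$ be the parent of
$j$. Since $g'_j(w^k)\ge x'_j$, the node that $q$ matches with $g'_j(w^k)$ is above
$x_j$. So it equals $g_j(w^j)$ for some $w^j\ge v^j$.
\end{proof}

Until the end of Lemma \ref{lm:master} we fix the following data. The model $M$ is
good for $(\ucal,E)$, $\delta=M\cap\oo$, and $Q$ is the poset of a target
$(T,T^*,R,C,f)\in M$. Moreover, $E'$ is an equivalence relation on $S_\delta$, each
of whose classes is a union of infinitely many $E$-classes. The $E$-classes will be
called \emph{classes} and the $E'$-classes \emph{blocks}.

A path $r$ of $R$ \emph{lies over} $t\in T^*_\delta$ if
$f(r\rs\gamma)=t\rs\gamma$ for all $\gamma\in C\cap\delta$. Every
$t\in T^*_\delta$ has such a path, because $\delta\in C$ and $t\in\ran f$.

\begin{lemma}\label{lm:class}
All the paths lying over a node $t\in T^*_\delta$ have the same class, which we
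call the class of $t$. Above each node of $T^*\rs\delta$ there are nodes of
$T^*_\delta$ of every class.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:cover} and the normality of $T$, the nodes $(r,r')$ of
$(R\otimes R)\rs C$ with $f(r)\ne f(r')$ are dense in $R\otimes R$. So by (III) two
paths of distinct classes cannot lie over the same node. For the second statement
we may assume that the given node is of the form $f(r)$. Apply Lemma
\ref{lm:good}(b) to $r$ and take the image under $f$.
\end{proof}

\begin{definition}
Let $m$ be a partial injection from $S_\delta$ to $T^*_\delta$. The vertices of the
multigraph $\Gamma(m)$ are the classes, and each $s\in\dom m$ is an edge from the
class of $s$ to the class of $m(s)$. We call $m$ \emph{loop-free} if $\Gamma(m)$ is
a forest and the two ends of every edge lie in the same block. A condition
$p\in Q\cap M$ \emph{agrees} with $m$ if $p(s\rs\tp(p))=m(s)\rs\tp(p)$ for all
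$s\in\dom m$.

Let $\Pi\in M$ be a diagram and $b=(b^j)_j$ a path of $U^\Pi$. We say that $m$
\emph{realizes} $(\Pi,b)$ if
\begin{itemize}
\item the classes of the paths $b^j$ are pairwise distinct,
\item for vertices from distinct components of $\Pi$ these classes lie in distinct
blocks,
\item for each edge $e$ from $j$ to $k$ we have $\sigma_e(b^j)\in\dom m$, and
$\rho_e(b^k)$ lies over $m(\sigma_e(b^j))$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lm:key}
Let $m$ be finite and loop-free, let $m$ realize $(\Pi,b)$, and let
$p\in Q\cap M$ agree with $m$. Let $\dcal\in M$ be dense and open in $Q$, and let
$\dot D\in M$ be a name for a dense subset of $W^\Pi$. Then there is $q\le p$ in
$\dcal\cap M$ which agrees with $m$ and forces $b\rs\xi\in\dot D$ for some
$\xi<\delta$.
\end{lemma}

\begin{proof}
On all high enough levels below $\delta$ the nodes of $\dom m$ have distinct
restrictions, and so do the nodes of $\ran m$. So by (E1) we may assume that the
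nodes $s\rs\gamma$, $s\in\dom m$, are pairwise distinct, where $\gamma=\tp(p)$.

We first enlarge $\Pi$ to a diagram that describes the whole of $m$. Identify each
vertex $j$ of $\Pi$ with the class of $b^j$, and each edge $e$ with $\sigma_e(b)$.
Then the forest of $\Pi$ becomes a subgraph of $\Gamma(m)$. Let $J$ be its vertex
set. Let $\Gamma^+$ be the finite forest consisting of $J$, all the edges of
$\Gamma(m)$ and their ends. Each component of $\Gamma^+$ lies in one block, so it
contains at most one component of $\Pi$. As $\Gamma^+$ has no cycle, every edge of
$\Gamma^+$ with both ends in $J$ is therefore an edge of $\Pi$.

For each vertex $j$ of $\Gamma^+$ apply Lemma \ref{lm:good}(d) to the following
paths of class $j$: the elements of $\dom m$ in this class, one path of $R$ over
each element of $\ran m$ of this class, and $b^j$ if $j\in J$. We obtain a tree
$U^j_+\in\ucal\cap M$, a path $c^j$ of it, and projections. For $j\in J$ these
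include a projection $\pi_j:U^j_+\to U^j$ with $\pi_j(c^j)=b^j$.

Label an edge $e$ of $\Pi$ from $j$ to $k$ by $\sigma_e\circ\pi_j$ and
$\rho_e\circ\pi_k$. Label any other edge $s$ by the projections that give $s$ and
the chosen path over $m(s)$. After numbering the vertices and edges by integers, we
have a diagram $\Pi^+\in M$ and a projection
$\pi=(\pi_j)_{j\in J}:U^{\Pi^+}\to U^\Pi$. By (III), $c=(c^j)_j$ is a generic path
of $U^{\Pi^+}$. Moreover $\pi(c)=b$, and a condition from $Q\cap M$ agrees with $m$
if and only if $c$ obeys it.

Let $X$ be the set of those $w\in U^{\Pi^+}$ for which there are $q\le p$ in $\dcal$
and $z\le\pi(w)$ such that $w$ obeys $q$ and $q\Vdash z\in\dot D$. Then $X\in M$.
We show that
\begin{equation}\tag{$\bullet$}
X\text{ is dense above }c\rs\gamma.
\end{equation}
This suffices: by genericity some $c\rs\xi$ with $\xi<\delta$ is then in $X$, and a
witness $q\in M$ is as required.

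Fix $u\ge c\rs\gamma$. It obeys $p$. Let $K$ consist of $J$ and one vertex from each
component of $\Gamma^+$ that misses $J$. Apply Lemma \ref{lm:lift} to $\Pi^+$, $u$
and $K$. This gives nodes $v^j$ for $j\in K$, and a pair for each edge which is not
in $\Pi$.

The trees $U^j$ are Suslin. So for $j\in J$ we can choose $y^j\in U^j$ covered by
$v^j$ via $\pi_j$, all of the same height. The node $y=(y^j)_{j\in J}$ is above
$b\rs\gamma$, so it obeys $p$. Apply Lemma \ref{lm:lift} for the second time, now to
$\Pi$, $y$ and a set consisting of one vertex from each component of $\Pi$. This
gives a pair for each edge of $\Pi$.

We have assigned one pair to each $s\in\dom m$, and its first member is above
$s\rs\gamma$. By (E2) some $p_1\le p$ contains all these pairs. By the second
application of Lemma \ref{lm:lift}, every $q\le p_1$ with $\tp(q)$ large enough is
obeyed by an extension of $y$. Hence $p_1\Vdash y\in W^\Pi$.

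Choose $q\le p_1$ in $\dcal$ and $z\ge y$ such that $q\Vdash z\in\dot D$. We may
assume that $\tp(q)$ exceeds the heights of $z$ and of all the $v^j$. Since
$q\Vdash z\in W^\Pi$, there is $z_1\ge z$ in $U^\Pi$ of height $\tp(q)$ which obeys
$q$.

For $j\in J$ we have $z_1^j\ge y^j$, so there is $w^j\ge v^j$ with
$\pi_j(w^j)=z_1^j$. For $j\in K\setminus J$ take any $w^j\ge v^j$ of height
$\tp(q)$. The first application of Lemma \ref{lm:lift} completes these to a node
$w\ge u$ which satisfies the equations of the edges outside $\Pi$. The equations of
the edges of $\Pi$ hold because $\pi(w)=z_1$. So $w$ obeys $q$, and $w\in X$. This
proves $(\bullet)$.
\end{proof}

\begin{lemma}\label{lm:master}
Every $p\in Q\cap M$ has an $(M,Q)$-generic extension which forces that $M[H]$ is
good for $(\ucal^H,E')$.
\end{lemma}

\begin{proof}
We construct conditions $p=p_0\ge p_1\ge\dots$ in $Q\cap M$ and finite loop-free maps
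$\emptyset=m_0\subset m_1\subset\dots$ such that $p_n$ agrees with $m_n$. There are
countably many tasks, of the four kinds below, and we attend to each of them
infinitely often. At step $n$ write $\gamma=\tp(p_n)$.
\begin{enumerate}
\item \emph{Put $s\in S_\delta$ into the domain.} If it is not there yet, pick a class
in the block of $s$ which is isolated in $\Gamma(m_n)$ and does not contain $s$. By
Lemma \ref{lm:class} there is $t\in T^*_\delta$ of this class above
$p_n(s\rs\gamma)$. Add $(s,t)$ to $m_n$.
\item \emph{Put $t\in T^*_\delta$ into the range.} This is symmetric, because every
class has an element above $p_n^{-1}(t\rs\gamma)$.
\item \emph{Connect two classes $A$ and $A'$ of the same block.} If they are in
distinct components of $\Gamma(m_n)$, pick $s\in A\setminus\dom m_n$. Extend
$p_n(s\rs\gamma)$ to a node of $T^*\rs\delta$ which is below no element of
$\ran m_n$. Take $t\in T^*_\delta$ of class $A'$ above that node, and add $(s,t)$ to
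$m_n$.
\item \emph{Treat a quadruple $(\Pi,b,\dcal,\dot D)$ as in Lemma \ref{lm:key}.} If
$m_n$ realizes $(\Pi,b)$, let $p_{n+1}$ be given by that lemma.
\end{enumerate}
Whatever is not mentioned in a step stays unchanged.

The union $m=\bigcup_nm_n$ is a loop-free bijection from $S_\delta$ onto
$T^*_\delta$. Every $p_n$ agrees with $m$, and the components of $\Gamma(m)$ are
exactly the blocks. A diagram with one vertex, together with any of its paths, is
always realized. So the sequence $\langle p_n:n<\omega\rangle$ meets every dense open
subset of $Q$ from $M$. In particular $\sup_n\tp(p_n)=\delta$. Therefore
\[
q=m\cup\bigcup_{n<\omega}p_n
\]
is an $(M,Q)$-generic condition.

Let $H$ be generic with $q\in H$. The ground model elements of $M[H]$ are just the
elements of $M$. So, by the elementarity of $M[H]$, $\oo$ is not collapsed, and
$\ucal^H$ is a stock. Also, every member of $\ucal^H\cap M[H]$ is of the form
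$W^\Pi[u]$ with $\Pi,u\in M$ as in Definition \ref{df:diagram}.

(I) Let $b$ be a path of such a tree $W^\Pi[u]$. Then $b$ obeys every $p_n$. So for
each edge $e$ from $j$ to $k$ the path $\rho_e(b^k)$ lies over $m(\sigma_e(b^j))$.
Thus $\sigma_e(b)$ is an edge of $\Gamma(m)$ from the class of $b^j$ to the class of
$b^k$. As $\Pi$ is connected, all coordinates of $b$ lie in one block.

We note one more property of $b$. By the choice of $u$, distinct edges of $\Pi$ give
distinct edges of $\Gamma(m)$. If two vertices of $\Pi$ had the same class, then the
route between them in $\Pi$ would give a closed walk in $\Gamma(m)$ without repeated
edges. A forest has no such walk. Hence $m$ realizes $(\Pi,b)$.

(II) Let $F$ be a finite subset of a block. The classes that meet $F$ lie in a finite
connected subgraph of $\Gamma(m)$. Apply Lemma \ref{lm:good}(d) at each vertex of this
subgraph, as in the proof of Lemma \ref{lm:key}, including the elements of $F$ among
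the paths. We get a connected diagram $\Pi\in M$ and a path $c$ of $U^\Pi$ with the
following properties: the elements of $F$ are among the coordinates of $c$, the nodes
$\sigma_e(c)$ are distinct, and $c$ obeys every member of $H\cap M$. By the
elementarity of $M[H]$ we have $c\rs\xi\in W^\Pi$ for all $\xi<\delta$. For large
$\xi<\delta$ the cone $W^\Pi[c\rs\xi]$ belongs to $\ucal^H\cap M[H]$, and $c$ is a
path of it.

(III) For $i\le k$ let $b_i$ be a path of $W^{\Pi_i}[u_i]\in\ucal^H\cap M[H]$, and
assume that these paths lie in distinct blocks. Let $\Pi$ be the disjoint union of the
$\Pi_i$, and put $b=(b_i)_i$. By the remark following (I), $m$ realizes $(\Pi,b)$, and
hence so does $m_n$ for all large $n$. The tasks of the fourth kind ensure that $b$ is
a generic path of $W^\Pi=\bigotimes_iW^{\Pi_i}$ with respect to $M[H]$. Then it is also
a generic path of the product of the cones $W^{\Pi_i}[u_i]$.
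\end{proof}

Now we can prove (A). It follows from Lemma \ref{lm:start} and the case $\alpha=0$ of
the next lemma.

\begin{lemma}\label{lm:iter}
Let $N$ be suitable, let $\alpha\le\beta$ be in $N$, and let $q\in P_\alpha$ be
$N$-good. Let $\dot p$ be a $P_\alpha$-name such that $q$ forces
$\dot p\in P_\beta\cap N$ and $\dot p\rs\alpha\in G_\alpha$. Then there is an $N$-good
$q^+\in P_\beta$ such that $q^+\rs\alpha=q$ and $q^+\Vdash\dot p\in G_\beta$.
\end{lemma}

\begin{proof}
We use induction on $\beta$, and may assume $\alpha<\beta$. The successor case reduces
to $\beta=\alpha+1$. Below $q$ the model $M=N[G_\alpha]$ is good for
$(\ucal_\alpha,E_\alpha)$. If $\alpha$ is odd, let $q^+(\alpha)$ name the last
coordinate of $\dot p$, and use Lemma \ref{lm:spec} if $Q_\alpha$ is non-trivial. If
$\alpha$ is even, let $q^+(\alpha)$ name the extension of this coordinate given by
Lemma \ref{lm:master} with $E'=E_{\alpha+1}$.

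Let $\beta$ be a limit ordinal. Choose $\alpha=\alpha_0<\alpha_1<\dots$ in $N$, cofinal
in $N\cap\beta$. Enumerate the dense open subsets of $P_\beta$ from $N$ as $\dcal_n$,
$n<\omega$. Also list, each infinitely often, the quadruples $(\eta,\dot Z,\dot D,b)$
such that
\begin{itemize}
\item $\eta\in N\cap\beta$, and $\dot Z\in N$ is a $P_\eta$-name for a subtree of a power
of $S$,
\item $\dot D\in N$ is a $P_\beta$-name for a dense subset of $\dot Z$,
\item $b$ is a finite tuple from $S_\delta$, where $\delta=N\cap\oo$.
\end{itemize}
Starting with $q_0=q$ and $\dot p_0=\dot p$, we define $N$-good conditions
$q_n\in P_{\alpha_n}$ and names $\dot p_n$ such that $q_n$ forces
$\dot p_n\in P_\beta\cap N$ and $\dot p_n\rs\alpha_n\in G_{\alpha_n}$.

Work in $V[G_{\alpha_n}]$ with $q_n\in G_{\alpha_n}$, and consider the $n$th quadruple.
Suppose that $\eta\le\alpha_n$ and that $b$ is a generic path of $Z$ with respect to
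$N[G_{\alpha_n}]$. The set
\[
\{z\in Z:\exists p'\le p_n\ (p'\rs\alpha_n\in G_{\alpha_n}\text{ and }
p'\Vdash_{P_\beta}z\in\dot D)\}
\]
is dense in $Z$ and belongs to $N[G_{\alpha_n}]$. So it contains some $b\rs\xi$ with
$\xi<\delta$. Take a witness $p'\in N[G_{\alpha_n}]\cap V=N$. If the supposition fails,
put $p'=p_n$. In either case choose $p_{n+1}\le p'$ in $\dcal_n\cap N$ with
$p_{n+1}\rs\alpha_n\in G_{\alpha_n}$. This defines $\dot p_{n+1}$. The inductive
assumption, applied to $q_n$ and $\dot p_{n+1}\rs\alpha_{n+1}$, gives $q_{n+1}$.

Let $q^+=\bigcup_nq_n$. It forces that $\dot p_n\rs\alpha_k\in G_{\alpha_k}$ for all $n$
and $k$. The support of a condition from $N$ is a subset of $N$. So, as in the usual
proof of the preservation of properness \cite{A}, $q^+$ forces $\dot p_n\in G_\beta$ for
all $n$. In particular $q^+$ is $(N,P_\beta)$-generic.

Assume $q^+\in G_\beta$. The model $N[G_\beta]$ has the same ordinals as $N$, and for
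$\eta\in N\cap\beta$ the stock $\ucal_\eta$ has an enumeration in $N[G_\eta]$. Therefore
\[
\ucal_\beta\cap N[G_\beta]=\bigcup\{\ucal_\eta\cap N[G_\eta]:\eta\in N\cap\beta\}.
\]
Since $E_\beta$ is the union of the earlier relations, (I) and (II) are inherited. Let
$b$ be a path of a product $Z$ as in (III), and let $D\in N[G_\beta]$ be dense in $Z$.
Paths with distinct $E_\beta$-classes have distinct $E_{\alpha_n}$-classes. So for all
large $n$ the path $b$ is generic with respect to $N[G_{\alpha_n}]$. At one of these steps
we treated $b$ together with names for $Z$ and $D$. Hence $b\rs\xi\in D$ for some
$\xi<\delta$.
\end{proof}

The argument for (B) is standard, cf.\ \cite{A}. It is usually given for proper iterands,
so we include it to show that the properness of $P_\beta$ suffices.

\begin{lemma}\label{lm:size}
Part {\rm(B)} of the induction hypothesis holds.
\end{lemma}

\begin{proof}
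Let $\beta<\oot$. By induction we may assume that the underlying set of each $Q_\eta$,
$\eta<\beta$, is a subset of $\oo$. Consider pairs $(N,p)$ with $N$ suitable and
$p\in P_\beta\cap N$. The \emph{type} of such a pair consists of the set $N\cap\beta$ and
the isomorphism type of $(N,\in)$ with the distinguished elements $p$ and
$\langle P_\eta:\eta\le\beta\rangle$. By CH there are at most $\oo$ types. For each type
choose a representative $(N,p)$ and an $(N,P_\beta)$-generic $q\le p$. We claim that
$q\Vdash p'\in G_\beta$ whenever $(N',p')$ has the same type. It follows that the chosen
conditions are dense in the separative quotient.

Let $h:N\to N'$ be the isomorphism. It fixes the elements of $N\cap(\beta+1)$ and of
$N\cap\oo$. Assume $q\in G_\beta$. We show by induction on $\eta\in N\cap(\beta+1)$ that
$r\in G_\eta\cap N$ implies $h(r)\in G_\eta$. If $\eta=\zeta+1$, then some
$r'\in G_\zeta\cap N$ below $r\rs\zeta$ forces that $r(\zeta)$ is a certain ordinal
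$\xi\in N\cap\oo$. Then $h(r')\in G_\zeta$ is below $h(r)\rs\zeta$ and forces
$h(r)(\zeta)=\xi$. So $h(r)\in G_\eta$. If $\eta$ is a limit, then
$h(r)\rs\zeta\in G_\zeta$ for all $\zeta\in N\cap\eta$, and the support of $h(r)$ is
contained in $N'\cap\eta=N\cap\eta$. So again $h(r)\in G_\eta$. Taking $r=p$ we get the
claim.

By properness, every real of $V_\beta$ has a nice name which involves only countably many
members of this dense set. There are only $\oo$ such names, so CH holds in $V_\beta$.
\end{proof}

Both parts of the induction hypothesis have now been verified, and Theorem \ref{tm:main}
is proved.
\end{proof}

\end{document}
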